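\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dist}{\operatorname{dist}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\thesubsection}{\thetheorem}

\begin{document}

\title[Genus and ends of embedded minimal surfaces]{On the genus and the number of ends\\ of embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
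We prove that for all integers $r\ge 3$ and $g\ge r-2$ there is a properly embedded minimal surface in $\RR^3$ with finite total curvature, genus $g$ and $r$ ends. This is the existence half of the finite topology conjecture of Hoffman and Meeks. Surfaces of genus $r-2$ and $r-1$ are found by a degree argument that counts only embedded surfaces. The nonzero count is then used to add any even number of handles.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{HM}, Hoffman and Meeks generalized Costa's surface \cite{Co} by constructing, for each $g\ge1$, a properly embedded minimal surface in $\RR^3$ with finite total curvature, genus $g$ and three ends. They conjectured that an orientable surface of genus $g$ with $r\ge3$ ends can be properly and minimally embedded in $\RR^3$ if and only if $r\le g+2$. (See \cite[Conjecture~1.1]{MPR}.) Meeks, P\'erez and Ros \cite{MPR} proved that $r$ is bounded in terms of $g$.

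As for existence, Wohlgemuth \cite{Wo} found examples with four ends, and Kapouleas \cite{Ka} found examples with any number of ends and very large genus. Traizet \cite{T1} obtained many more from balanced configurations of small necks. Weber and Wolf \cite{WW} treated odd $r\ge5$ and all $g\ge r-2$, but their surfaces are proved to be embedded only outside a compact set. To our knowledge, the literature contains embedded examples of every predicted genus only for $r=3$.

In this paper, we show that all the predicted topological types occur.

\begin{theorem}\label{main}
If $r\ge3$ and $g\ge r-2$, then there is a connected, properly embedded minimal surface in $\RR^3$ with finite total curvature, genus $g$ and $r$ ends.
\end{theorem}

The case $r=3$ is the theorem of \cite{HM}, so we assume that $r\ge4$. We do not address the other half of the conjecture, the inequality $r\le g+2$.

The strategy comes from Hoffman and White \cite{HW}, who extended the degree theory of Tomi--Tromba \cite{TT} and White \cite{Wh} to surfaces with symmetries. One fixes a class of embedded symmetric surfaces whose topology is determined by the fixed points of a half-turn. One shows that the number of such surfaces, counted mod $2$ or with signs, does not change when the boundary conditions are deformed, and one computes that number in a degenerate situation. The theorems of \cite{HW} concern compact surfaces and do not apply here, so we carry out the count directly, in a finite dimensional space of Weierstrass data.

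First, in Section~\ref{Disks}, we describe minimal disks that meet two perpendicular vertical planes orthogonally. These Weierstrass data are of the kind used in \cite{WW}. We allow part of the boundary to move off the planes, and we find a condition that implies embeddedness and is preserved by this motion. Section~\ref{Compactness} contains the necessary compactness. In Section~\ref{Counting}, we move the boundary far away and find that the count is $\pm1$ (Theorem~\ref{degree}). This gives embedded surfaces of genus $r-2$ and $r-1$.

We then add any even number of handles (Theorem~\ref{handles}) by joining two adjacent planar ends along a distant ring of small necks. The technique of opening necks, and the balancing condition, are due to Traizet \cite{T1}, who also used a distant ring of necks in \cite{T2} to attach a new end to a given surface. Our ring leaves the number of ends unchanged. We do not know whether the surfaces to which we attach it are nondegenerate; the nonzero degree takes the place of that hypothesis.

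\section{Minimal disks in a quadrant}\label{Disks}

We write points of $\RR^3=\CC\times\RR$ as $(X,h)$, where $X=x+iy$. If $h$ is harmonic, $dh$ denotes the holomorphic form $2\partial h$. Together with a meromorphic function $G$, it determines a conformal minimal map, locally, by
\begin{equation}\label{weierstrass}
 dX=\tfrac12\bigl(\overline{G^{-1}dh}-G\,dh\bigr).
\end{equation}
The Gauss map is $G$ and the metric is $\frac12(|G|+|G|^{-1})|dh|$.

\stepcounter{theorem}
\subsection{The period map}
Fix $n\ge2$ and $N\in\{n,n+2\}$. Let $\DD$ be the $(N+n)$-dimensional space of data $d=(\lambda,a,b)$ with
\[
 \lambda>0,\qquad 0<a_1<\dots<a_N,\qquad 1=b_1<\dots<b_n .
\]
On the upper half-plane, let $h=\log|z|$ and
\begin{equation}\label{G}
 G=-\lambda z^{1/2}\prod_{i=1}^N\Bigl(1-\frac z{a_i}\Bigr)^{-(-1)^i/2}
 \prod_{j=1}^n\Bigl(1+\frac z{b_j}\Bigr)^{3(-1)^j/2}.
\end{equation}
We use the coordinate $\zeta=\log z=t+i\theta$ on the strip $S=\{0<\theta<\pi\}$, so that $h=t$. Writing $G=e^{u+i\phi}$, we have
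\begin{equation}\label{derivatives}
 X_t=-e^{i\phi}\sinh u,\qquad X_\theta=-ie^{i\phi}\cosh u .
\end{equation}

The points $V_i=\log a_i$ divide the line $\theta=0$ into \emph{inner edges} $E_0,\dots,E_N$. The points $P_j=\log b_j+i\pi$ divide the line $\theta=\pi$ into \emph{outer edges} $F_0,\dots,F_n$. We call the $V_i$ and $P_j$ \emph{marked points}. At each of them $u$ tends to $\pm\infty$, and we call that sign the \emph{sign} of the point. Thus $V_i$ has sign $(-1)^i$ and $P_j$ has sign $(-1)^{j+1}$. On the edges we have:
\[
\begin{array}{c|cccc}
 & E_i,\ i\text{ even} & E_i,\ i\text{ odd} & F_j,\ j\text{ even} & F_j,\ j\text{ odd}\\ \hline
 \phi & \pi & \pi/2 & 3\pi/2 & 0\\
 X_\theta/|X_\theta| & i & 1 & -1 & -i\\
 \text{constant coordinate} & y & x & x & y
\end{array}
\]
On each edge, the other horizontal coordinate has zero normal derivative.

Let $p_i$ and $\ell_j$ be the values of the constant coordinates on $E_i$ and $F_j$. We normalize $X$ so that $\ell_0=\ell_1=0$, and we define a continuous map $\Pi:\DD\to\RR^{N+n}$ by
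\[
 \Pi(d)=(p_0,\dots,p_N,\ell_2,\dots,\ell_n).
\]
The map $X$ is continuous at $V_i$, where its two coordinates are $p_{i-1}$ and $p_i$. Hence
\begin{equation}\label{edge}
 (-1)^i\int_{E_i}\sinh u\,dt=p_{i+1}-p_{i-1}\qquad(0<i<N).
\end{equation}

We will use two symmetries in local arguments. Exchanging $x$ and $y$ replaces $(u,\phi)$ by $(-u,3\pi/2-\phi)$. Reversing $t$ replaces $u(t,\theta)$ by $-u(-t,\theta)$. Both preserve the table, up to renumbering of the edges.

\begin{definition}
We say that $d$ is \emph{admissible} if every $\ell_j$ is zero and every $p_i$ is nonnegative.
\end{definition}

\begin{lemma}\label{positive}
If $d$ is admissible, then each of $x$ and $y$ is positive in $S$ and on the open edges on which it is not constant.
\end{lemma}

\begin{proof}
Consider one of the points $z=0,\infty,-b_j$, and let $w$ be the square root of a local coordinate there. Then $X$ is equal to a constant, plus a nonzero multiple of $1/w$ or $1/\bar w$, plus $O(|w|)$. The function $x$ is equal to a constant $c\ge0$ on one of the two adjacent edges and satisfies the Neumann condition on the other. Thus
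\[
 x=c+c'|w|^{-1}\sin\vartheta+O(|w|),
\]
where $\vartheta\in[0,\pi/2]$ is the angle from the first edge and $c'\neq0$. By the table, $x$ increases as one enters $S$ from that edge, so $c'>0$. Hence $\liminf x\ge0$ at each of these points. The maximum principle, with reflection across the Neumann edges, gives the assertion for $x$. The same proof applies to $y$.
\end{proof}

Let $\Sigma$ be the double cover of the $z$-sphere branched at $0$, $\infty$, the $a_i$ and the $-b_j$. It has genus $(N+n)/2$, and $G$ is meromorphic on it. The half-plane is a fundamental domain for the group $\Gamma$ generated by two commuting reflections $\iota_x,\iota_y$ of $\Sigma$. These fix the edges on which $x$ and $y$, respectively, are constant, and
\[
 G\circ\iota_x=-\overline G,\qquad G\circ\iota_y=\overline G .
\]

If $\Pi(d)=0$, then Schwarz reflection in the planes $x=0$ and $y=0$ extends $(X,h)$ to a single-valued map on $\Sigma\setminus\{0,\infty,P_1,\dots,P_n\}$. At $V_i$, the form $dh$ has a simple zero and $G$ has a simple zero or pole, so the map is an immersion. It is proper and has finite total curvature. It has catenoidal ends at $0$ and $\infty$, and a horizontal planar end at height $\log b_j$ at each $P_j$. We denote this surface by $M_d$.

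\stepcounter{theorem}
\subsection{A condition that implies embeddedness}
Rotation about the vertical axis gives the Jacobi field
\[
 J=\langle X,-ie^{i\phi}\rangle\sech u .
\]
It satisfies
\[
 \Delta J+WJ=0,\quad\text{where }W=2|\nabla u|^2\sech^2u,
\]
and $\int_SW<\infty$ because the total curvature is finite. By \eqref{derivatives},
\begin{equation}\label{radial}
 \partial_\theta|X|^2=2J\cosh^2u .
\end{equation}

\begin{definition}
An admissible $d$ is \emph{outward} if $J>0$ in $S$.
\end{definition}

\begin{proposition}\label{embedded}
If $d$ is outward and $\Pi(d)=0$, then $M_d$ is embedded.
\end{proposition}

\begin{proof}
By \eqref{radial}, $(|X|,h)$ is injective on the fundamental domain. By Lemma~\ref{positive}, the image of that domain lies in $\{x\ge0,\ y\ge0\}$, and a point is mapped to a plane of symmetry only if it is fixed by the corresponding reflection. Hence the equivariant extension is injective.
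\end{proof}

\begin{lemma}\label{test}
Let $d$ be admissible. Suppose that for some $\kappa<1$,
\[
 \int_{\{J<0\}}W\chi^2\le\kappa\int_S|\nabla\chi|^2
\]
for all Lipschitz functions $\chi$ with compact support in $S$. Then $d$ is outward.
\end{lemma}

\begin{proof}
We have $J=p_i\sech u\ge0$ on $E_i$ and $J=0$ on $F_j$. Also $J\to0$ at $V_i$, where $X$ is bounded, and at $P_j$, where $|X|\sech u=O(|\zeta-P_j|)$. Finally, $J\to0$ as $|t|\to\infty$, because there $|X|\sech u$ is bounded and $X$ is asymptotically parallel to $e^{i\phi}$.

Thus $\chi=(-J-\eps)^+$ has compact support for each $\eps>0$, and
\[
 \int|\nabla\chi|^2=\int W\chi^2+\eps\int W\chi
 \le\kappa\int|\nabla\chi|^2+\eps\Bigl(\int W\Bigr)^{1/2}\Bigl(\int|\nabla\chi|^2\Bigr)^{1/2}.
\]
Letting $\eps\to0$ shows that $J\ge0$. Since $|X|\to\infty$ at $P_1$, equation \eqref{radial} shows that $J\not\equiv0$. Hence $J>0$ by the strong maximum principle.
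\end{proof}

\begin{proposition}\label{clopen}
The outward data form an open and closed subset of the admissible data.
\end{proposition}

\begin{proof}
A limit of outward data has $J\ge0$, so it is outward by Lemma~\ref{test}.

Now consider admissible data converging to an outward $d$. The sets $\{J<0\}$ leave every compact subset of $S$. Let $\delta=\dist(\cdot,\partial S)$. Since $\phi$ is bounded, $|\nabla u|=|\nabla\phi|\le C/\delta$. Thus $W\delta^2\le C\sech^2u$, which is uniformly small near the marked points and for large $|t|$. Near the rest of $\partial S$, the function $W$ is uniformly bounded. Hence $W\delta^2\to0$ uniformly on $\{J<0\}$. Hardy's inequality $\int\chi^2/\delta^2\le4\int|\nabla\chi|^2$ now shows that Lemma~\ref{test} applies.
\end{proof}

\section{Compactness}\label{Compactness}

Let $\mathbf p=(1,2,\dots,N+1,0,\dots,0)$. For $s\ge0$, an \emph{$s$-solution} is a $d\in\DD$ with $\Pi(d)=s\mathbf p$. Such a $d$ is admissible, and the right side of \eqref{edge} is $2s$. In this section we consider a sequence of $s$-solutions, with $s$ depending on the index. We suppress the index and pass to subsequences freely.

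Let $U(t)$ be the mean of $u$ over the segment at height $t$. By \eqref{G}, $U$ is piecewise linear. Where the segment joins $E_i$ to $F_j$,
\[
 U'=\begin{cases}(-1)^j/2&\text{if $i-j$ is even,}\\ (-1)^j&\text{if $i-j$ is odd.}\end{cases}
\]
Outside any fixed neighborhood of the marked points, $u-U$ is bounded. It decays exponentially with the distance from the marked points, as does its gradient.

\stepcounter{theorem}
\subsection{Limits}
Given a height $t_*$, put $\mu=U(t_*)$ and translate $t_*$ to $0$. Away from the marked points, $e^{-\mu}G$ converges to a product $G_\infty$ of the same kind, in which the exponents of colliding points are added. Up to an additive constant, $X/\cosh\mu$ converges to a map $X_\infty$.

We may also magnify by a factor $1/\eps\to\infty$ about a point of $\partial S$. In that case $\mu$ is the value of $u$ at distance $\eps$ from that point along the normal, we divide $X$ by $\eps\cosh\mu$, and the limit domain is a half-plane.

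In both cases the convergence is locally uniform up to the inner edges, even if some of the $V_i$ collide. Indeed, the first product in \eqref{G} has argument in $[-\pi/2,0]$. The Schwarz lemma, applied to its square, gives the local bound
\begin{equation}\label{holder}
 |G|^{\pm1}\le Ce^{\pm\mu}\delta^{-1/2},
\end{equation}
where $\delta$ is the (magnified) distance to the line $\theta=0$.

If $\mu\to\pm\infty$, we say that the limit is \emph{flat}, with sign $\pm$. Then $X_\infty$ is holomorphic or antiholomorphic, and its derivative has modulus $|G_\infty|^{\pm1}$. At a marked point of the opposite sign, $X_\infty$ has a corner of angle $3\pi/2$ (for a $V_i$) or $5\pi/2$ (for a $P_j$).

\begin{lemma}\label{Psep}
The distances between the $P_j$ are bounded below.
\end{lemma}

\begin{proof}
Suppose not. Let $\eps\to0$ be the least of these distances, and magnify by $1/\eps$ about a pair that realizes it. In the limit we see $k\ge2$ distinct points $v_1<\dots<v_k$ on the boundary of a half-plane, with alternating exponents $\pm3/2$. Each of $x$ and $y$ vanishes on one of the adjacent edges. So no additive constant is needed, and $X_\infty$ takes values in the closed first quadrant.

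If the limit is flat, there is a corner of angle $5\pi/2$, which is impossible. Thus $G$ itself converges. If $k$ is odd, then $X_\infty$ is asymptotic at infinity to a multiple of $v^{5/2}$ or $\bar v^{5/2}$, which is also impossible.

Hence $k$ is even, and we may assume that $x=0$ on the two unbounded edges. On those edges $y_v=\sinh u$ and
\[
 u=u_0-\frac cv+O(v^{-2}),\qquad c=\frac32\sum_l(v_{2l}-v_{2l-1})>0 .
\]
Since $y\ge0$ as $v\to\pm\infty$, we must have $u_0=0$. But then $y=-c\log|v|+O(1)$, a contradiction.
\end{proof}

\begin{lemma}\label{near}
If $t$ is the height of a marked point, then
\[
 s+|X(t+i\pi/2)|\le C\cosh U(t).
\]
In particular, the limit at such a height needs no additive constant, and it takes values in the closed first quadrant.
\end{lemma}

\begin{proof}
By \eqref{holder}, the point $V_i$ can be joined to an outer edge by a path through $t+i\pi/2$ whose image has length at most $C\cosh U(t)$. Both coordinates of $X(V_i)$ lie between $s$ and $(N+1)s$, and one coordinate vanishes at the other end of the path. This proves the assertion for $V_i$.

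For $P_j$, Lemma~\ref{Psep} gives paths with the same length bound from $t+i\pi/2$ to $F_{j-1}$, to $F_j$, and to an inner edge. At their endpoints $x$ vanishes once, $y$ vanishes once, and one coordinate is at least $s$.
\end{proof}

\begin{lemma}\label{Vsep}
The distances between the $V_i$ are bounded below.
\end{lemma}

\begin{proof}
Suppose that $V_k,\dots,V_l$, with $l>k$, is a maximal set of colliding points, and take the limit at that height. By \eqref{edge} and the uniform convergence, $s=o(\cosh\mu)$. Hence $X_\infty(0)=0$.

If the number of colliding points is even, then $G_\infty$ is regular at $0$. One coordinate of $X_\infty$ is nonnegative, satisfies the Neumann condition near $0$, and vanishes at $0$. So it vanishes identically. By \eqref{derivatives}, the limit of $\phi$ is then constant. This is impossible, because $\phi$ takes different values on inner and outer edges.

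Thus the number is odd, and so at least three. Let $\sigma=(-1)^k$. If $\sigma\mu\to-\infty$, then $X_\infty$ has a corner of angle $3\pi/2$ at the origin of the quadrant. So $\sigma\mu$ is bounded below. With $\eps=V_l-V_k$, it follows that
\[
 \sigma u(V_k+i\eps)=\sigma\mu+\tfrac12\log(1/\eps)+O(1)\to\infty .
\]
Magnifying by $1/\eps$ therefore gives a flat limit of sign $\sigma$.

Consider the integrals $\int_{E_i}\sinh u\,dt$ for $k\le i<l$, rescaled in the same way as $X$. Such an integral tends to zero if $E_i$ shrinks to a point after magnification. Otherwise it tends to a nonzero number of sign $\sigma$. At least one of these edges does not shrink, and by \eqref{edge} all the integrals have the same absolute value. So all of them have sign $\sigma$. But by \eqref{edge} their signs alternate.
\end{proof}

Let $M$ be the largest value of $|U|$ at the heights of the marked points, and let $R=e^M$. If $M$ is bounded, then the data converge in $\DD$, by Lemmas~\ref{Psep} and~\ref{Vsep} and the formula for $U'$.

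Suppose that $M\to\infty$. Divide the marked points into \emph{groups} of bounded diameter whose mutual distances tend to infinity. We call the parts of $S$ between, above and below the groups \emph{gaps}. A gap is \emph{steep} if $|U'|=1$ on it. The two unbounded gaps are not steep, because $N-n$ is even.

A group is \emph{large} if $|U|\ge M-O(1)$ at its heights, and its \emph{sign} is then the sign of $U$. The limit at a large group is flat and lies in the quadrant. Hence any $P_j$ in a large group has the sign of the group, and there is at most one such $P_j$.

\begin{proposition}\label{scale}
If $M\to\infty$, then $s/R$ is bounded below by a positive constant.
\end{proposition}

\begin{proof}
Suppose that $s=o(R)$. In the limit at a large group, each $V_i$ of the group is mapped to the origin, so it has the sign of the group. Thus there is at most one such $V_i$. Passing a large group of positive sign lowers $U'$ by $3/2$ for a $P_j$ and by $1/2$ for a $V_i$. Since $U'\in\{\pm\frac12,\pm1\}$, there are three types of large group:
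\begin{itemize}
\item[$(PV)$] Both adjacent gaps are steep.
\item[$(P)$] Exactly one adjacent gap is steep.
\item[$(V)$] Exactly one adjacent gap is steep. On the other, $|U|$ increases away from the group, so by the definition of $M$ that gap is unbounded.
\end{itemize}
In all cases, $|U|$ decreases as one leaves the group along a steep gap.

Consider a large group $T$ and an adjacent steep gap. By the two symmetries, we may assume that $T$ is positive and lies above the gap. The gap is then bounded by an outer edge on which $x=0$ and an inner edge $E_i$ on which $x=p_i$. Write $U=t-t_0$ on the gap, and let $Z=e^{\zeta-t_0}$. Put $\alpha=e^{t_0}/a_k$ if $T$ contains some $V_k$, and $\alpha=0$ if not. Put $\beta=e^{t_0}/b_j$ if $T$ contains some $P_j$, and $\beta=0$ if not. Then $\alpha+\beta$ is comparable to $1/R$. We assign to this side of $T$ the weight
\[
 q=\frac{\beta}{\alpha+\beta}.
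\]

\begin{claim}
The group at the other end of the gap is large and has the opposite sign. If $q'$ is its weight on this gap, then $q+q'\le\frac12+o(1)$.
\end{claim}

\begin{proof}[Proof of claim]
On the gap,
\[
 G=iZA(Z)B(1/Z),
\]
where $A$ and $B$ collect the factors from the marked points above and below, and $A(0)=B(0)=1$. The contribution of $T$ to $A$ is $(1-\alpha Z)^{-1/2}(1+\beta Z)^{-3/2}$.

Follow $E_i$ upward, using $y_t=-\sinh u$. In the flat limit at $T$, the function $y$ tends to zero at the upper end of this edge. If $\alpha>0$, this is because that end is $V_k$. If $\alpha=0$, it is because $|G_\infty|\to0$ as $t\to+\infty$ and $y=0$ on the opposite edge. Consequently, on the part of the gap where $\cosh U=o(R)$,
\begin{equation}\label{position}
 y=\frac12\int_0^{1/\alpha}\frac{dZ}{(1-\alpha Z)^{1/2}(1+\beta Z)^{3/2}}+o(R)
 =\frac1{\alpha+\beta}+o(R).
\end{equation}
By Lemma~\ref{near}, the next group $T'$ below $T$ must be large. Since $U$ is linear on the gap, $T'$ is negative.

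The contribution of $T'$ to $B$ is $(1-\alpha'/Z)^{1/2}(1+\beta'/Z)^{3/2}$, where $\alpha'$ and $\beta'$ are the corresponding numbers for $T'$. Applying \eqref{position} to $T'$ gives $\alpha'+\beta'=(1+o(1))(\alpha+\beta)$.

Now integrate $x_\theta=\frac12\operatorname{Re}\bigl(ZAB+(ZAB)^{-1}\bigr)$ across the strip at height $t_0$. The Laurent coefficients are real, so only the constant terms contribute. These are
\[
 \tfrac12(3\beta'-\alpha')+o(1/R)\quad\text{and}\quad\tfrac12(3\beta-\alpha)+o(1/R).
\]
Therefore
\[
 0\le p_i=-\int_0^\pi x_\theta\,d\theta=\frac\pi2(\alpha+\beta)\bigl(1-2q-2q'+o(1)\bigr).\qedhere
\]
\end{proof}

A group of type $(P)$ has weight $1$, so by the claim there is no such group. Starting from any large group and following steep gaps, we obtain a chain of groups of type $(PV)$ with a group of type $(V)$ at each end. The chain contains all the marked points. So it has $n$ groups of type $(PV)$ and $n+1$ steep gaps. The two weights of a group $\{P_j,V_k\}$ are $a_k/(a_k+b_j)$ and $b_j/(a_k+b_j)$, and their sum is $1$. Summing the claim over the gaps gives $n\le(n+1)/2$, which is false since $n\ge2$.
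\end{proof}

\begin{corollary}\label{compact}
For each $s_1$, the set $\{(d,s):\Pi(d)=s\mathbf p,\ 0\le s\le s_1\}$ is compact.
\end{corollary}

\begin{proposition}\label{large}
Suppose that $s\to\infty$, and let $k=N-n$. Then $R$ is comparable to $s$, every group is large, and no gap is steep. The groups are
\[
 T_j=\{P_j,V_{j+k}\}\qquad(1\le j\le n),
\]
together with $T_0=\{V_1,V_2\}$ if $k=2$. The sign of $T_j$ is $(-1)^{j+1}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{near}, $M\to\infty$. That lemma and Proposition~\ref{scale} then show that $R$ is comparable to $s$ and that every group is large. Consecutive groups have opposite signs, so each bounded gap contains a zero of $U$. The segment at that height has an image of bounded length. If the gap were steep, this image would join two parallel planes at distance $p_i\ge s$. So no gap is steep.

It follows that each group has an even number of marked points. The function $U$ is monotone along each outer edge. Hence, apart from the $n$ groups that contain a $P_j$, there is at most one group at the bottom, of sign $-1$, and at most one at the top, of sign $(-1)^n$.

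If $V_i$ and $V_{i+1}$ lie in the same group, then by \eqref{edge} that group has sign $(-1)^i$. So no group contains three of the $V_i$, and each $P_j$ is accompanied by exactly one. If $k=2$, two remain. They cannot form a group at the top, because $(-1)^{N-1}\ne(-1)^n$.
\end{proof}

\section{Counting the embedded surfaces}\label{Counting}

\begin{theorem}\label{degree}
Let $n\ge2$ and $N\in\{n,n+2\}$. There is an open set $\UU$ with compact closure in $\DD$ such that $\Pi\ne0$ on $\partial\UU$,
\[
 \deg(\Pi,\UU,0)=\pm1,
\]
and $M_d$ is embedded for every zero $d$ of $\Pi$ in $\UU$.
\end{theorem}

\begin{proof}
We first count the $s$-solutions for large $s$, using the groups of Proposition~\ref{large}. For $j\ge1$, define the \emph{shape} of $T_j$ to be $a_{j+k}/b_j$, and its \emph{size} to be $e^{|U(\log b_j)|}/s$. For $T_0$, use $a_2/a_1-1$ and $e^{|U(\log a_1)|}/s$. If these numbers are prescribed in a fixed compact subset of $(0,\infty)$ and $s$ is large, then the slopes $\pm\frac12$ determine the lengths of the gaps, and $U(0)$ determines $\lambda$. So the shapes and sizes are coordinates on the corresponding part of $\DD$.

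To $T_j$, $j\ge1$, we attach the pair of numbers
\[
 (p_{j+k}-\ell_{j-1},\ p_{j+k-1}-\ell_j),
\]
and to $T_0$ the pair $(p_2-p_0,\ p_1-\ell_0)$. Together these pairs are obtained from $\Pi$ by an invertible linear map, and at $s\mathbf p$ all their entries are positive multiples of $s$.

Let $s\to\infty$ with the shapes and sizes in a compact set. After division by $s$, each pair converges uniformly to the lengths of two adjacent inner edges in the flat limit at its group. This follows by integrating \eqref{derivatives} along those edges, since the segments at the zeros of $U$ have images of bounded length. For a group of shape $a$, the two lengths are
\[
 c\int_0^a\frac{(a-z)^{1/2}\,dz}{z^{1/2}(1+z)^{3/2}},\qquad
 c\int_a^\infty\frac{(z-a)^{1/2}\,dz}{z^{1/2}(1+z)^{3/2}},
\]
where $c$ is the size times a positive continuous function of $a$. (For $T_0$, use $z/a_1-1$ as the variable.) The first integral increases strictly from $0$, and the second decreases strictly to $0$. Thus the map from shape and size to the two lengths is a homeomorphism of $(0,\infty)^2$.

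The limiting system therefore has exactly one solution. Fix a compact box about it. For large $s$, the degree of $\Pi-s\mathbf p$ on the box is $\pm1$. By Proposition~\ref{large}, the shapes and sizes of any sequence of $s$-solutions with $s\to\infty$ converge to the solution of the limiting system. So for large $s$ the interior of the box contains all the $s$-solutions.

\begin{claim}
For large $s$, every $s$-solution is outward.
\end{claim}

\begin{proof}[Proof of claim]
On a small fixed half-disk about $V_i$ we have $|\nabla u|\le\frac12|\zeta-V_i|^{-1}+C$, so $W\le\frac35|\zeta-V_i|^{-2}$. At heights whose distance from all the groups exceeds a large constant, $|\nabla u|$ is close to $\frac12$, so $W\le\frac35$. On these disjoint regions, apply Wirtinger's inequality to semicircles and to segments, respectively. This bounds the integral of $W\chi^2$ over them by $\frac35\int_S|\nabla\chi|^2$.

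On the rest of $S$, $W\to0$ uniformly. This is clear away from the $P_j$, since $|u|\ge M-C$ there. Near $P_j$, which has the sign of its group, $W\le CR^{-2}|\zeta-P_j|$. Since $\int_S\chi^2\le\int_S|\nabla\chi|^2$, Lemma~\ref{test} applies.
\end{proof}

Fix a large $s_1$. By Proposition~\ref{clopen}, the pairs $(d,s)$ with $d$ outward form an open and closed part of the compact set in Corollary~\ref{compact}. Choose an open neighborhood of this part in $\DD\times[0,s_1]$ whose closure is compact and contains no other solutions. By homotopy invariance, the degree of $\Pi-s\mathbf p$ on the slice at $s$ does not depend on $s$. At $s=s_1$ it is $\pm1$, by the claim and the preceding count. Let $\UU$ be the slice at $s=0$, and apply Proposition~\ref{embedded}.
\end{proof}

\begin{corollary}\label{base}
For each $r\ge4$ there are properly embedded minimal surfaces of finite total curvature with $r$ ends and with genus $r-2$ and $r-1$.
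\end{corollary}

\begin{proof}
Take $n=r-2$. The surface $M_d$ has $n+2$ ends and genus $(N+n)/2$.
\end{proof}

\section{Adding handles}\label{Handles}

\begin{theorem}\label{handles}
Let $n\ge2$ and $N\in\{n,n+2\}$, and let $m\ge2$ be even. Then there is a connected, properly embedded minimal surface of finite total curvature with $n+2$ ends and genus $(N+n)/2+m$.
\end{theorem}

Together with Corollary~\ref{base}, this proves Theorem~\ref{main}: for $r=n+2\ge4$, every $g\ge r-2$ differs from $r-2$ or $r-1$ by an even nonnegative integer.

Some of our equations will make sense only after others have been solved, so we use the following form of the stability of degree.

\begin{lemma}\label{tietze}
Let $K$ be the closure of a bounded open subset of a Euclidean space, and let $\Phi=(\Phi^1,\dots,\Phi^l)$ be a continuous map on $K$ with no zeros on the boundary and with nonzero degree. For small $\tau>0$, suppose that $\Phi^j_\tau$ is defined and continuous on the set where $\Phi^1_\tau,\dots,\Phi^{j-1}_\tau$ vanish, and that the supremum of $|\Phi^j_\tau-\Phi^j|$ over that set tends to zero as $\tau\to0$. Then for small $\tau$ the $\Phi_\tau^j$ have a common zero. These zeros accumulate only at zeros of $\Phi$.
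\end{lemma}

\begin{proof}
By Tietze's theorem, the differences $\Phi^j_\tau-\Phi^j$ have uniformly small continuous extensions to $K$. The resulting map has the same degree as $\Phi$.
\end{proof}

\stepcounter{theorem}
\subsection{The Riemann surface and the Gauss map}
Let $\UU$ be as in Theorem~\ref{degree} and let $d\in\overline\UU$. On $\Sigma$, the function $G$ has a triple pole at $P_1$ and a triple zero at $P_2$. Put
\[
 g_1=1/G,\quad g_2=G,\quad \eps_1=1,\quad\eps_2=-1 .
\]
For $k=1,2$, a real multiple of a cube root of $g_k$ is a coordinate $w$ at $P_k$ in which $\iota_y$ and $\iota_x$ are $w\mapsto\bar w$ and $w\mapsto-\bar w$, and
\begin{equation}\label{normal}
 g_k=\kappa_kw^3,\qquad dh=2\eps_k\kappa_k\bigl(1+O(w^2)\bigr)\,w\,dw .
\end{equation}
Here $\kappa_k$ is real and nonzero. Fix $\delta>0$, independent of $d$, so that the two disks $|w|\le2\delta$ are disjoint, and so that on them $|g_k|$ and the term $O(w^2)$ are less than $1/10$.

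We introduce further parameters $\xi=(\sigma,B_1,B_2,D_1,D_2)$. Here $\sigma$ is a real number, and the others are even real polynomials in a variable $v$. The $B_k$ are monic of degree $m$, with $B_1(0)=-1$, and the $D_k$ have degree at most $m$. We let $\xi$ range over a small closed ball $\BB$ about
\[
 \xi_0=(m-1,\ v^m-1,\ v^m-1,\ 0,\ 0).
\]
Define positive numbers $\gamma$ and $\eta$ by
\begin{equation}\label{gamma}
 \eta=(\sigma+2)\gamma,\qquad(2m+2)\gamma=\log b_2+\eta,
\end{equation}
and let
\[
 f_1^0=\frac\eta2-\frac{\gamma vB_1'}{2B_1},\qquad
 f_2^0=-\frac{\gamma vB_2'}{2B_2},\qquad
 f_k=f_k^0+\frac{D_k}{B_k}.
\]
At $\xi_0$,
\[
 f_1=\frac\gamma2\,\frac{v^m-m-1}{v^m-1},\qquad f_2=-\frac{\gamma m}2\,\frac{v^m}{v^m-1}.
\]
Thus if $\BB$ is small, the polynomial $A_k=B_kf_k$ has degree exactly $m$, and its zeros stay away from those of $B_k$. The latter are simple. There is one, $v_k(\omega)$, near each $m$th root of unity $\omega$.

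For small $\tau>0$, let $L=\log(1/\tau)$ and $v=w/\tau$, and let
\[
 \tilde g_k=\kappa_kw^3+L^{-1}w\,f_k(v).
\]
From the disk $|w|\le\delta$, remove the $m$ disks about the poles on which $|\tilde g_k|>1$. They have radius comparable to $\tau/L$ in the coordinate $v$. We call what remains \emph{sheet $k$}.

Replace the disk about $P_k$ in $\Sigma$ by sheet $k$. Near $|w|=\delta$ we attach it by the map
\[
 w\mapsto w\bigl(1+f_k/(L\kappa_kw^2)\bigr)^{1/3},
\]
which tends to the identity and pulls $g_k$ back to $\tilde g_k$. Define $G=1/\tilde g_1$ on sheet~1 and $G=\tilde g_2$ on sheet~2. Finally, glue the boundary curve about $v_1(\omega)$ to the one about $v_2(\bar\omega)$ by matching the values of $G$.

The result is a compact Riemann surface $\widetilde\Sigma$ of genus $(N+n)/2+m$, with a meromorphic function $G$ and an action of $\Gamma$. The part outside the two sheets is the \emph{base}. For a small fixed $\varrho>0$, the circles of radius $\varrho$ about $v_1(\omega)$ and $v_2(\bar\omega)$ bound an annulus on which $G$ is a coordinate. We call it the \emph{neck} $\omega$.

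\stepcounter{theorem}
\subsection{The height function}
Let $h$ be the harmonic function on $\widetilde\Sigma$ with three singularities, as follows:
\begin{itemize}
\item $h-\log|z|\to0$ at $z=\infty$;
\item $h-(\eta/L)\log|w|$ is bounded at the point $w=0$ of sheet~1;
\item $h-(1-\eta/(2L))\log|z|$ is bounded at $z=0$.
\end{itemize}
It exists because the residues of $dh$ add up to zero. It is unique, and hence $\Gamma$-invariant, and it depends continuously on $(d,\xi)$. Below, $o(1)$ refers to $\tau\to0$, uniformly in $(d,\xi)$.

\begin{lemma}\label{height}
The function $h$ converges to $\log|z|$ on compact subsets of $\Sigma\setminus\{0,\infty,P_1,P_2\}$. It is uniformly bounded on the set $K$ obtained by removing fixed disks about $z=0,\infty$ and the disk $|v|<1/2$ of sheet~1. On sheet $k$, outside the necks,
\begin{equation}\label{dh}
 dh=2\eps_k\kappa_k\bigl(1+O(w^2)+o(1)\bigr)\,w\,dw+\frac{2\eps_k}L\bigl(f_k^0(v)+o(1)\bigr)\frac{dv}v,
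\end{equation}
where $O(w^2)$ is the term in \eqref{normal}. On each neck,
\begin{equation}\label{neck}
 dh=-\frac\gamma L\bigl(1+O(\varrho)+o(1)\bigr)\frac{dG}G .
\end{equation}
\end{lemma}

\begin{proof}
Assume for the moment that $h$ is uniformly bounded on $K$. Any limit of $h$ is harmonic on $\Sigma\setminus\{0,\infty\}$, since the singularities at $P_1$ and $P_2$ are removable. It has the same singularities and normalization as $\log|z|$, so it is $\log|z|$.

Expand $h$ in Fourier series on the annuli $\tau<|v-v_k(\omega)|<\varrho$, where it is bounded. By Cauchy's formula, on sheet $k$ outside the necks, $dh$ is the sum of:
\begin{itemize}
\item a form holomorphic on the whole disk $|w|<\delta$;
\item the form $\eta\,dv/(Lv)$, if $k=1$;
\item for each pole $v_*$, a form
\[
 \Bigl(-\frac{\eps_k\gamma_*}{L(v-v_*)}+O\bigl(\tau|v-v_*|^{-2}\bigr)\Bigr)dv,
\]
where $\gamma_*$ is real and bounded.
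\end{itemize}
The number $\gamma_*$ measures the flux through the neck, so it is the same on both sheets; call it $\gamma_\omega$. The first form is invariant under $w\mapsto-w$, and it converges to the form in \eqref{normal}.

On the annuli $2\tau<|w|<\delta$ the logarithm of the ratio of the radii is $L+O(1)$. Integrating across them, we find that on compact subsets of the punctured $v$-planes,
\[
 h=-\eta+\sum\gamma_\omega+o(1)\ \text{ on sheet 1},\qquad
 h=\log b_2-\sum\gamma_\omega+o(1)\ \text{ on sheet 2}.
\]
On a neck the corresponding logarithm is $(2+o(1))L$, so $h$ changes across it by $2\gamma_\omega+o(1)$. Thus for each $\omega$,
\[
 2\gamma_\omega=\log b_2+\eta-2\sum_{\omega'}\gamma_{\omega'}+o(1).
\]
By \eqref{gamma}, $\gamma_\omega=\gamma+o(1)$, which gives \eqref{dh}. Formula \eqref{neck} holds on the two boundary circles of a neck by \eqref{dh}, and hence throughout the neck by the maximum principle.

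If $\max_K|h|$ were unbounded, we could apply the same argument to $h/\max_K|h|$. The limit on $\Sigma$ would be zero, and $\log b_2$ and $\eta$ would be replaced by zero in the equations above. So the normalized functions would tend to zero on the base and on compact subsets of the punctured $v$-planes. By the maximum principle on the remaining annuli, they would tend to zero uniformly on $K$, a contradiction.
\end{proof}

\stepcounter{theorem}
\subsection{The equations}
There are four sets of equations. We give each one together with its limit as $\tau\to0$.

\smallskip\noindent
{\bf 1. The zeros of $dh$.} On sheet $k$, outside the necks, consider the even holomorphic functions
\[
 \mathcal G=\frac{L\tilde g_k}w=L\kappa_kw^2+f_k(v),\qquad
 \mathcal H=\frac{\eps_kLw}2\,\frac{dh}{dw}.
\]
We require that $Q=\mathcal H/\mathcal G$ be holomorphic.

By Rouch\'e's theorem, $\mathcal G$ has $m+2$ zeros. Of these, $m$ converge in the coordinate $v$ to the zeros of $A_k$. The other two are $\pm w_*$, where $w_*^2$ is real and $L\kappa_kw_*^2\to-f_k(\infty)$. Let $\mathcal R$ be the polynomial in $v$ of degree less than $m$ that agrees with $B_k\mathcal H$ at the first $m$ zeros, counted with multiplicity. It is even and real, and it depends continuously on the parameters by Hermite's integral formula. Define
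\[
 \mathcal Z_k=-\mathcal R-\frac{\mathcal H(w_*)}{f_k(\infty)}\,A_k .
\]
Since $A_k$ has degree $m$, this polynomial vanishes if and only if $Q$ is holomorphic.

By \eqref{dh}, $B_k\mathcal H\to A_k-D_k$ near the zeros of $A_k$. So $-\mathcal R$ converges to the remainder of $D_k$ on division by $A_k$. Also $-\mathcal H(w_*)\to f_k(\infty)-f_k^0(\infty)$, which is the coefficient of $v^m$ in $D_k$. The leading coefficient of $A_k$ is $f_k(\infty)$. Therefore
\[
 \mathcal Z_k\to D_k .
\]

From now on we assume that $\mathcal Z_1=\mathcal Z_2=0$, so that $D_k=o(1)$. We have
\begin{equation}\label{Q}
 \frac{dh}{\tilde g_k}=2\eps_kQ\,\frac{dw}{w^2}.
\end{equation}
By \eqref{dh} and the maximum principle, $|Q-1|\le1/5$ on the sheet outside the necks, and $Q\to1$ on compact subsets of the $v$-plane minus the poles. By \eqref{neck}, $dh$ does not vanish on the necks.

On the base, $dh$ vanishes at the $V_i$ and at the $P_j$, $j\ge3$, by invariance under the half-turn $\iota_x\iota_y$. By Hurwitz's theorem these zeros are simple and there are no others. Hence the metric is regular except at $n+2$ points, at each of which one of $G^{\pm1}dh$ has a double pole and the other is holomorphic. These points are $z=0$, $z=\infty$, the $P_j$ with $j\ge3$, and the centers of the two sheets.

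\smallskip\noindent
{\bf 2. The periods of the base.} The base has a simply connected fundamental domain for $\Gamma$, namely the half-plane with two half-disks removed. On it we define $X$ by \eqref{weierstrass}. The same coordinates as before are constant on the edges, and their values define a vector $\widetilde\Pi$. By Lemma~\ref{height},
\[
 \widetilde\Pi\to\Pi(d).
\]
If $\widetilde\Pi=0$, then $X$ extends by reflection to a single-valued equivariant map on the base, minus its ends.

\smallskip\noindent
{\bf 3. The periods around the necks.} Let $c_\omega$ be the positively oriented circle of radius $\varrho$ about $v_1(\omega)$. It is homologous to the negatively oriented circle about $v_2(\bar\omega)$. Define
\[
 \mathcal F_\omega=\frac{L^2}{\pi i\,\gamma^2\tau}\;\overline{\int_{c_\omega}dX}.
\]
By symmetry, $\mathcal F$ lies in the space $\mathcal E$ of complex vectors with $\mathcal F_{\bar\omega}=\overline{\mathcal F_\omega}$ and $\mathcal F_{-\omega}=-\mathcal F_\omega$. This space has real dimension $m/2$.

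On the circle in sheet $k$, formula \eqref{dh} gives
\[
 \tilde g_k\,dh=2\eps_k\tau L^{-2}\bigl((f_k^0)^2+o(1)\bigr)dv .
\]
We evaluate $\int G^{-1}dh$ on sheet~1 and $\int G\,dh$ on sheet~2. Since the $f_k^0$ have real coefficients, the result is
\[
 \mathcal F_\omega\to\mathcal F^0_\omega:=\frac2{\gamma^2}\Bigl(\Res_{v_1(\omega)}(f_1^0)^2+\Res_{v_2(\omega)}(f_2^0)^2\Bigr).
\]
This limit depends only on $\sigma$, $B_1$ and $B_2$. At a simple zero $v_*$ of a polynomial $B$, the residue of $(vB'/B)^2$ is $v_*(2+v_*B''/B')$. Hence if $B_1=B_2=B$, then
\begin{equation}\label{force}
 \mathcal F^0_\omega=v\,\frac{vB''-\sigma B'}{B'}\qquad\text{at }v=v_1(\omega).
\end{equation}

\smallskip\noindent
{\bf 4. The periods through the necks.} Assume also that $\widetilde\Pi=0$ and $\mathcal F=0$. Then $X$ extends from the base to single-valued maps $X_1$ and $X_2$ on the two punctured sheets. (The loop about the center of a sheet is homologous to a combination of its boundary curves.) On the neck $\omega$, the difference $X_1-X_2$ is a constant. Let $\mathcal X_\omega$ be $\tau$ times that constant. By symmetry, $\mathcal X\in\mathcal E$.

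By \eqref{Q}, $|dX|\le C|dw|/|w|^2$ on the sheets outside the necks. Thus $\tau|X_k|\le C/|v|$ for $|v|\ge2$. Since $Q\to1$ and $\tilde g_k\to0$, it follows that
\begin{equation}\label{Xlimit}
 \tau X_1\to1/v,\qquad\tau X_2\to1/\bar v
\end{equation}
on compact subsets of the punctured $v$-planes.

On a neck, $|G|^{\pm1}\le CL\varrho/\tau$. So by \eqref{neck} a radial path across it has length at most $C\varrho/\tau$. As $\varrho$ can be taken arbitrarily small,
\[
 \mathcal X_\omega\to\mathcal X^0_\omega:=\frac1{v_1(\omega)}-\frac1{v_2(\omega)}.
\]
If $\mathcal X=0$ as well, then $X$ is single-valued on $\widetilde\Sigma$ minus the $n+2$ ends.

\begin{proof}[Proof of Theorem~\ref{handles}]
The limit of the four sets of equations is
\[
 \Phi(d,\xi)=\bigl(D_1,D_2,\ \Pi(d),\ \mathcal F^0,\ \mathcal X^0\bigr).
\]
Up to the order of its components, this is the product of $\Pi$ and a map of $\xi$ alone. The latter map has a nondegenerate zero at $\xi_0$, as we now check.

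The equation $\mathcal X^0=0$ says that $B_2=B_1$, and its derivative with respect to $B_2$ is invertible. Put $B_1=B_2=\sum\beta_lv^l$. By \eqref{force}, $\mathcal F^0$ is then obtained by an invertible linear map from the coefficients of the odd polynomial $vB''-\sigma B'$, which has degree less than $m$. These coefficients are
\[
 l(l-1-\sigma)\beta_l\qquad(l=2,4,\dots,m),
\]
with $\beta_m=1$. They vanish at $\xi_0$. Their derivative there with respect to $(\beta_2,\dots,\beta_{m-2},\sigma)$ is diagonal, with nonzero entries $l(l-m)$ for $l<m$ and $-m$ for $l=m$.

Thus if $\BB$ is small, Theorem~\ref{degree} shows that $\Phi$ has degree $\pm1$ on $\overline\UU\times\BB$. By Lemma~\ref{tietze}, all the equations have a common solution for each small $\tau$. This gives a connected, proper minimal immersion with finite total curvature, $n+2$ ends and genus $(N+n)/2+m$. Along a sequence $\tau\to0$, the parameters converge to $(d,\xi_0)$, where $d\in\UU$ and $\Pi(d)=0$. The immersions converge smoothly to the embedded surface $M_d$ on compact subsets of $\Sigma\setminus\{0,\infty,P_1,\dots,P_n\}$.

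It remains to prove embeddedness. Fix a large $\rho$. In $M_d$, the cylinder $|X|=\rho$ cuts off the $n+2$ ends along closed curves that lie in disjoint horizontal slabs. For small $\tau$, the compact part of our surface bounded by the corresponding curves is embedded and lies inside the cylinder.

By \eqref{neck}, each neck converges on compact subsets of $\{0<|G|<\infty\}$, after translation and dilation by $L$, to a vertical catenoid with waist radius $\gamma$. Sheet~2 corresponds to the upper half. Thus a solid vertical cylinder of radius $2\gamma/L$ cuts an embedded annulus from the middle of the neck. By \eqref{Xlimit}, these $m$ thin cylinders are disjoint and lie far outside $|X|=\rho$.

Remove the compact part and the $m$ annuli. There remain $n+2$ pieces, one for each end. On each piece $|G|\ne1$, so $X$ is a proper local diffeomorphism. It has one preimage near infinity. It maps the boundary curves homeomorphically onto disjoint circles, and near each boundary curve the image lies outside the circle. The number of preimages therefore drops from one to zero on entering each circle. So each piece is a graph over the exterior of its circles.

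The graphs coming from sheets 1 and 2 have the same domain. The second is above the first on the boundary. It is also above the first near infinity, where $h$ is bounded on sheet~2 and tends to $-\infty$ on sheet~1. By the maximum principle for the minimal surface equation, the two graphs are disjoint. Let $Y$ be their union with the $m$ annuli. Then $Y$ is embedded.

By the maximum principle for $h$, the set $Y$ lies below the top of the slab that belongs to $P_2$. Each end $P_j$ with $j\ge3$ stays in its own slab, and the end $z=\infty$ stays above the bottom of its slab. So these pieces are disjoint from each other and from $Y$.

Finally, Lemma~\ref{height} and \eqref{Xlimit} give a constant $C$, independent of $\rho$ and of small $\tau$, such that
\[
 h\ge-C-(\eta/L)\log|X|\ \text{ on }Y,\qquad h\le C-\log|X|\ \text{ on the end }z=0 .
\]
(The second estimate holds because $|X|$ is comparable to $|z|^{-1/2}$ on that end.) If $\rho$ was chosen large enough, the end $z=0$ lies below $Y$ and below all the other pieces. Hence the surface is embedded.
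\end{proof}

\begin{remark}
All the surfaces constructed here have two perpendicular vertical planes of symmetry. Those of genus $r-2$ and $r-1$ have two catenoidal ends and $r-2$ planar ends. The others have three catenoidal ends and $r-3$ planar ends. We do not know whether the former, for odd $r$, coincide with the surfaces of the same genus in \cite{WW}.
\end{remark}

\begin{thebibliography}{MPR}

\bibitem[Co]{Co} C.~J. Costa, \emph{Example of a complete minimal immersion in $\RR^3$ of genus one and three embedded ends}, Bol. Soc. Brasil. Mat. \textbf{15} (1984), 47--54.

\bibitem[HM]{HM} D. Hoffman and W.~H. Meeks III, \emph{Embedded minimal surfaces of finite topology}, Ann. of Math. (2) \textbf{131} (1990), 1--34.

\bibitem[HW]{HW} D. Hoffman and B. White, \emph{On the number of minimal surfaces with a given boundary}, arXiv:0807.0933.

\bibitem[Ka]{Ka} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. \textbf{47} (1997), 95--169.

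\bibitem[MPR]{MPR} W.~H. Meeks III, J. P\'erez and A. Ros, \emph{Bounds on the topology and index of minimal surfaces}, Acta Math. \textbf{223} (2019), 113--149; arXiv:1605.02501.

\bibitem[TT]{TT} F. Tomi and A.~J. Tromba, \emph{Extreme curves bound embedded minimal surfaces of the type of the disc}, Math. Z. \textbf{158} (1978), 137--145.

\bibitem[T1]{T1} M. Traizet, \emph{An embedded minimal surface with no symmetries}, J. Differential Geom. \textbf{60} (2002), 103--153.

\bibitem[T2]{T2} M. Traizet, \emph{A minimal surface with unbounded curvature}, arXiv:1006.3389.

\bibitem[WW]{WW} M. Weber and M. Wolf, \emph{Teichm\"uller theory and handle addition for minimal surfaces}, Ann. of Math. (2) \textbf{156} (2002), 713--795.

\bibitem[Wh]{Wh} B. White, \emph{New applications of mapping degrees to minimal surface theory}, J. Differential Geom. \textbf{29} (1989), 143--162.

\bibitem[Wo]{Wo} M. Wohlgemuth, \emph{Minimal surfaces of higher genus with finite total curvature}, Arch. Rational Mech. Anal. \textbf{137} (1997), 1--25.

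\end{thebibliography}

\end{document}
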